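\documentclass[11pt,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[margin=1.15in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\M}{\mathcal M}
\newcommand{\e}{\varepsilon}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\tr}{\operatorname{tr}}

\title[H\"older interactive branching]{Super-Brownian motion with H\"older interactive branching rate: well-posedness and a counterexample}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider super-Brownian motion whose branching rate $\gamma(t,X_t,x)$ depends on the whole population $X_t$ in a non-Lipschitz way. The martingale problem is well posed in every dimension if $\gamma$ is bounded, uniformly positive, smooth in $x$, and $\beta$-H\"older in $X_t$ for some $\beta>\frac12$, with respect to a Sobolev norm of sufficiently negative order. For each fixed Sobolev norm, we also construct a time-dependent rate with a small positive H\"older exponent for which uniqueness fails. The uniqueness proof is a generalized coupling. Since the noise is degenerate, the damping in the coupling is supplied by a Poisson skeleton of the solution, and it is reinforced by a control in the directions where the noise is active.
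\end{abstract}

\maketitle

\section{Introduction}

Let $E$ be $\R^d$ or a cubic flat torus $\T$ of dimension $d\ge1$, and let $\M$ be the space of finite measures on $E$ with the weak topology. We study the $\M$-valued diffusion written formally as
\begin{equation}\label{spde}
\partial_tX_t=\tfrac12\Delta X_t+b(t,X_t,x)X_t+\sqrt{\gamma(t,X_t,x)X_t}\,\dot W .
\end{equation}
It describes a large population of Brownian individuals whose growth rate $b$ and branching rate $\gamma$ respond to the state of the population. We write $\mu(f)=\int f\,d\mu$.

\begin{definition}\label{def}
A solution of \eqref{spde} started from $\mu_0\in\M$ is a continuous adapted $\M$-valued process $X$ with $X_0=\mu_0$ such that, for each $f\in C_b^\infty(E)$,
\[
M_t(f)=X_t(f)-\mu_0(f)-\int_0^tX_r\big(\tfrac12\Delta f+b(r,X_r,\cdot)f\big)\,dr
\]
is a local martingale with $\langle M(f)\rangle_t=\int_0^tX_r(\gamma(r,X_r,\cdot)f^2)\,dr$.
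\end{definition}

When $\gamma$ depends on $X_t$, the branching property and the log-Laplace duality are lost. Uniqueness in law in this situation is a long-standing problem; see Perkins \cite[Chapter V]{Per02} and the introduction of \cite{LXY}. If $E$ is replaced by a finite set, H\"older continuity of positive rates is enough \cite{BP03}. We ask whether there is a H\"older theory in the continuum.

Our first theorem answers this for exponents above $\frac12$. Let $B_R$ be the closed centred ball of radius $R$ if $E=\R^d$, and let $B_R=\T$ if $E=\T$. Let $\M_R$ be the set of measures of mass at most $R$ supported in $B_R$.

\begin{theorem}\label{main}
For each $d\ge1$ and $\beta\in(\frac12,1]$ there is an integer $s=s(d,\beta)$ with the following property. Suppose that, for every $R<\infty$:

$\mathbf{H1}$ The map $\gamma:[0,\infty)\times\M\times E\to[\gamma_0,\gamma_1]$ is continuous, where $0<\gamma_0\le\gamma_1<\infty$.

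$\mathbf{H2}$ We have $\|\gamma(t,\mu,\cdot)\|_{C^s(B_R)}\le C_R$ for $t\le R$ and $\mu\in\M_R$.

$\mathbf{H3}$ For $t\le R$, $x\in B_R$ and $\mu,\nu\in\M_R$,
\[
|\gamma(t,\mu,x)-\gamma(t,\nu,x)|\le C_R\|\mu-\nu\|_{H^{-s}(E)}^\beta .
\]

$\mathbf{H4}$ The map $b$ is bounded and Borel measurable.

Then for every compactly supported $\mu_0\in\M$, equation \eqref{spde} has a solution started from $\mu_0$, and its law is unique.
\end{theorem}

\begin{remark}
Let $\phi,k,\rho$ be smooth and compactly supported, with $\rho\ge0$. For $\beta\in(\frac12,1]$ the theorem covers
\[
\gamma=1+\rho(x)\big(|\mu(\phi)|^\beta\wedge1\big)
\qquad\text{and}\qquad
\gamma=1+\int\rho(x-y)\big(|k*\mu(y)|^\beta\wedge1\big)\,dy .
\]
The second rate depends on infinitely many observables of $\mu$. No ellipticity of the observables is assumed. In the first example with $\phi\ge0$, the noise of $X_t(\phi)$ vanishes on the set $\{\mu(\phi)=0\}$ where the rate fails to be Lipschitz.
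\end{remark}

The second theorem shows that, for fixed $s$, a lower bound on $\beta$ is necessary.

\begin{theorem}\label{counter}
Let $E=\R^d/\mathbb Z^d$, let $b=0$, and let $s>d/2$ be an integer. There is a continuous rate $\gamma(t,\mu)\in[1,2]$, independent of $x$ and satisfying $\mathbf{H3}$ with $\beta=1/(4s+3)$, for which \eqref{spde} has two solutions started from Lebesgue measure with mutually singular laws.
\end{theorem}

We do not claim that $\frac12$ is optimal. The case where $\beta\le\frac12$ is fixed and $s$ is large remains open. Rates depending on pointwise values of a density are outside our assumptions.

\subsection{Related literature}

\subsubsection{Works on interactive branching}
Existence for continuous coefficients goes back to M\'el\'eard and Roelly \cite{MR}, and such processes arise as limits of locally regulated populations \cite{EKLRT}. Interaction in $b$ is handled by Dawson's Girsanov theorem \cite{Daw}. Interaction in the motion was treated by Perkins \cite{Per95,Per02} and by Donnelly and Kurtz \cite{DK}. Dawson and March \cite{DM} proved uniqueness for Fleming--Viot processes whose resampling rate is close to a constant in a strong norm.

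On finite sets, continuous branching rates were studied in \cite{ABBP} and H\"older rates in \cite{BP03}, with an extension to countable sets in \cite{BP04}. On the line, where the solution has a density, classes of interactive rates are treated in \cite{JXY,LXY}. We know of no earlier uniqueness theorem for non-Lipschitz interactive branching rates of super-Brownian motion in dimension $d\ge2$.

\subsubsection{Works on generalized couplings}
Kulik and Scheutzow \cite{KS} proved weak uniqueness for non-degenerate delay equations with H\"older coefficients by adding a large damping term to an approximating equation and removing it with Girsanov's theorem. Han applied this idea to stochastic heat and wave equations \cite{HanHeat,HanWave}, and our argument is modelled on \cite{HanWave}. For the non-degenerate heat equation the method has since reached every positive exponent \cite{Han23,HanFull}. These results rely on an invertible noise coefficient.

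\subsubsection{Works on skeletons and leverage}
The process of Section \ref{skel} is a critical version of the backbone decomposition of Evans and O'Connell \cite{EO}. It corresponds to the particles below a fixed level in the Poisson representation of Kurtz and Rodrigues \cite{KR}, and we construct it by Kurtz's Markov mapping theorem \cite{Ku}. The function $K_\e$ of Section \ref{adapted} is known in statistics as a leverage function, the reciprocal of a regularized Christoffel function \cite{PBV}.

\subsection{Plan of this paper}
The method of \cite{KS,HanWave} would compare a solution $X$ with an approximation $Z$ carrying the extra drift $\lambda(X-Z)$. Here the noise acts only on the support of $X$, so Girsanov's theorem cannot remove that drift. Instead we enlarge the filtration by a branching particle system $\eta$ that is a Poisson sample of $\lambda X$. In the larger filtration $X$ has the additional drift $\gamma(\eta-\lambda X)$. An approximation driven by the same particles is therefore attracted to $X$ at a rate of order $\lambda$.

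To make $Z$ autonomous, we change the branching rate of the particles from $\lambda\gamma(X)$ to $\lambda\gamma(Z)$. There are about $\lambda^2$ branching events per unit time, so the relative entropy is at most of order
\[
\lambda^2\,\E\int\|X_t-Z_t\|^{2\beta}\,dt .
\]
We prove that, up to small powers of $\lambda$, the error $\|X-Z\|$ is always at most $\lambda^{-1}$ and has time integral at most $\lambda^{-2}$. The entropy is then of order $\lambda^{1-2\beta}$, again up to a small power.

The bound on the time integral is the main work. It uses norms that depend on $X_t$, an estimate showing that small isolated clusters are rare, and a second damping term of strength almost $\lambda^2$ acting in the range of the noise.

Section \ref{sec2} contains the estimates on the covariance operator. Theorem \ref{main} is proved in Section \ref{sec3}, and Theorem \ref{counter} in Section \ref{sec4}.

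\section{Estimates of the covariance operator}\label{sec2}

In this section $E=\T$, $b=0$, $s\ge d+3$, and $\mathbf{H1}$, $\mathbf{H2}$ hold. Fix $T>0$ and $R>T\vee\mu_0(1)$. Constants $c,C$ may depend on these data. They never depend on the parameters $\e$ and $\lambda$ introduced below. The semigroup generated by $\frac12\Delta$ is denoted by $P_t$.

\subsection{Functional analytic preliminaries}
Equip $H=H^s(\T)$ with the Hilbert norm $\|f\|^2=\sum_{|\alpha|\le s}\varrho^{2|\alpha|}\|\partial^\alpha f\|_{L^2}^2$. Leibniz's rule gives $\langle gf,f\rangle\ge(\inf g-C\varrho\|g\|_{C^s})\|f\|^2$ for $\varrho\le1$. Let $\mathcal C$ be the convex hull of the functions $\gamma(t,\mu,\cdot)$ with $t\le T$ and $\mu\in\M_R$. We fix $\varrho>0$ so small that
\begin{equation}\label{accretive}
\langle gf,f\rangle\ge\tfrac12\gamma_0\|f\|^2,\qquad g\in\mathcal C,\ f\in H .
\end{equation}

We identify each distribution $D\in H^{-s}$ with its Riesz representative in $H$, so that $D(f)=\langle D,f\rangle$. Then $\|D\|$ is equivalent to the $H^{-s}$ norm, and $\M_R$ is a compact convex subset of $H$. The Laplacian commutes with this identification. We write $gf$ for the product of two functions. The product of a function $g$ with a distribution $D$ is $g^*D$, where $g^*$ is the adjoint in $H$ of $f\mapsto gf$.

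For $D\in H$ define a self-adjoint operator $a(D)$ by $\langle a(D)f,h\rangle=D(fh)$. For a measure, $a(\mu)=\int\delta_x\otimes\delta_x\,\mu(dx)$.

\begin{lemma}\label{nuclear}
For $D\in H$ and $\e\in(0,1]$,
\[
\|a(D)\|_{\HS}\le\tr|a(D)|\le C\|D\|,\qquad \tr\big(|a(D)|\wedge\e\big)\le C(1+\|D\|)\e^{1-d/s}.
\]
\end{lemma}

\begin{proof}
Let $m_j\asymp(1+|j|)^s$, $j\in\mathbb Z^d$, be the norms of the Fourier modes. Up to normalization, $\|D\|^2=\sum|\hat D(j)|^2m_j^{-2}$, and $a(D)$ has matrix entries $\hat D(j-k)/(m_jm_k)$. If $|k|\ge|j|$, then $m_{j-k}\le Cm_k$. Thus the part of row $j$ with $|k|\ge|j|$ has norm at most $C\|D\|/m_j$, and the same holds for columns.

Hence $a(D)$ is a sum of operators of rank at most one, two for each $j$, with norms at most $C\|D\|/m_j$. This proves the first bound. The terms with $|j|\le\e^{-1/s}$ have total rank at most $C\e^{-d/s}$. The others have total trace norm at most $C\|D\|\e^{1-d/s}$. This proves the second bound.
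\end{proof}

\subsection{Estimates in adapted norms}\label{adapted}
Given $\mu\in\M_R$ and $\e\in(0,1]$, put $a=a(\mu)$, $J_\e=(a+\e)^{-1}$, and
\[
\|f\|_\e^2=\mu(f^2)+\e\|f\|^2,\qquad |D|_\e^2=\langle J_\e D,D\rangle,\qquad
K_\e(x)=|\delta_x|_\e^2=\sup_{f\neq0}\frac{f(x)^2}{\|f\|_\e^2}.
\]
The two norms are dual to each other. For an operator $S$ we write $|S|_\e=\|J_\e^{1/2}S\|_{\HS}$. Both $|\cdot|_\e$ and $K_\e$ increase as $\e$ decreases. From the definitions and Lemma \ref{nuclear},
\begin{gather}
c\|D\|\le|D|_\e\le\e^{-1/2}\|D\|,\qquad |g^*D|_\e\le C\|g\|_{C^s}|D|_\e,\label{mult}\\
K_\e\le C/\e,\qquad \mu(K_\e)=|a^{1/2}|_\e^2\le C\e^{-d/s}.\label{dim}
\end{gather}
We also set $\mathsf r_\e(D)=\|J_\e^{1/2}a(D)J_\e^{1/2}\|_{\HS}$.

\begin{lemma}\label{relative}
We have $|a(D)|_\e^2\le C\e^{-d/s}|D|_\e^2$ and $\mathsf r_\e(D)^2\le C(1+\mu(K_\e^2))|D|_{\e^2}^2$.
\end{lemma}

\begin{proof}
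Let $f=J_{\e'}D$, so that $\|f\|_{\e'}=|D|_{\e'}$. Then $D$ is the sum of the signed measure $f\mu$ and an element of norm at most $\sqrt{\e'}|D|_{\e'}$. Taking $\e'=\e$ gives
\[
|a(D)|_\e\le C\mu(|f|K_\e^{1/2})+C|D|_\e .
\]
Taking $\e'=\e^2$ gives $\mathsf r_\e(D)\le\mu(|f|K_\e)+C|D|_{\e^2}$. Apply the Cauchy--Schwarz inequality and \eqref{dim}.
\end{proof}

For $\e\ge0$ let $\psi_\e(y)=\sqrt{y_++\e}-\sqrt\e$.

\begin{lemma}\label{roots}
Let $Y\in H$, $a'=a(Y)$, $D=\mu-Y$ and $\e,\e'\in(0,1]$.
\begin{enumerate}
\item[(a)] $\|\psi_\e(a')-\psi_0(a')\|_{\HS}^2\le C(1+\|Y\|)\e^{1-d/s}$.
\item[(b)] $\|\psi_\e(a)-\psi_\e(a')\|_{\HS}\le|a(D)|_\e$.
\item[(c)] If $\mathsf r_\e(D)\le\frac12$, then $|\psi_\e(a)-\psi_\e(a')|_\e^2\le2\mathsf r_\e(D)^2$.
\item[(d)] $\|J_\e^{1/2}(\psi_{\e'}(a')^2-a)\|_{\rm op}\le|a(D)|_\e+2\sqrt{\e'}$.
\end{enumerate}
Moreover $Y\mapsto\psi_\e(a(Y))$ is Lipschitz from $H$ to the Hilbert--Schmidt operators.
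\end{lemma}

\begin{proof}
Part (a) follows from Lemma \ref{nuclear} and $|\psi_\e(y)-\psi_0(y)|^2\le|y|\wedge\e$.

Let $(x_j,e_j)$ and $(y_k,e'_k)$ be orthonormal eigensystems of $a$ and $a'$. For any function $\psi$,
\[
\langle e_j,(\psi(a)-\psi(a'))e_k'\rangle=(\psi(x_j)-\psi(y_k))\langle e_j,e_k'\rangle .
\]
This identity holds for any two compact self-adjoint operators, and it gives the Lipschitz property. We combine it with
\[
|\psi_\e(x)-\psi_\e(y)|\le\frac{|x-y|}{\sqrt{x+\e}+\sqrt{y_++\e}},\qquad x\ge0 .
\]
Keeping the first term of the denominator gives (b). In (c) we have $a'+\e\ge\frac12(a+\e)$. Keeping the second term bounds the left side by $\|J_\e^{1/2}a(D)(a'+\e)^{-1/2}\|_{\HS}^2\le2\mathsf r_\e(D)^2$. For (d), use that $\psi_{\e'}^2$ is $1$-Lipschitz and that $|\psi_{\e'}(x)^2-x|\le2\sqrt{\e'x}$ for $x\ge0$.
\end{proof}

\subsection{A second moment bound for the leverage function}
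Let $X$ be any solution, and put $\sigma_R=\inf\{t:X_t(1)\ge R\}$. From now on the adapted norms and $K_\e$ are formed with $\mu=X_t$. By \eqref{dim}, $X_t(K_\e^2)\le C\e^{-1-d/s}$ before $\sigma_R$. On average the factor $\e^{-1}$ can be removed.

\begin{proposition}\label{leverage}
For each $\kappa\in(0,1)$ there is $s_1(\kappa,d)$ such that, if $s\ge s_1$, then for all small $\e$,
\[
\E\int_0^{T\wedge\sigma_R}X_t(K_\e^2)\,dt\le C\e^{-\kappa}.
\]
\end{proposition}

\begin{proof}
Put $\zeta=\kappa/(d+13)$ and $k=\lceil1/\zeta\rceil$, and take $s>\max(d/\zeta,\,k+1+d/2)$. Set
\[
r=\e^\zeta,\qquad \ell=\log(1/\e),\qquad \vartheta=\ell^{-k-1}.
\]
Call a quantity \emph{negligible} if it is $O(\e^N)$ for every $N$.

Fix $t\in[\e,T]$ and put $h=t\wedge r^3$. We shall prove that, for $1\le\omega\le C/\e$,
\begin{equation}\label{tail}
\E\big[1_{\{t<\sigma_R\}}X_t\{K_\e>\omega\}\big]\le\frac{C\e^{-(d+9)\zeta}}{h\omega^2}.
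\end{equation}
Integrating against $2\omega\,d\omega\,dt$, and using \eqref{dim} for $t\le\e$, then proves the proposition.

If $\omega\le\e^{-\zeta}/h$, then \eqref{tail} follows from \eqref{dim} and Markov's inequality. We may therefore assume that $m:=\e^{-\zeta}/\omega$ lies in $[\e,h]$. Condition on the past at time $t-h$, assume $\mu:=X_{t-h}\in\M_R$, and put $\nu=\mu P_h$.

If $K_\e(x)>\omega$, there is $f\in H$ with $f(x)=1$ and $\|f\|_\e^2<1/\omega$. By Sobolev embedding and Markov's inequality,
\begin{equation}\label{witness}
f(x)=1,\qquad\|f\|_{C^{k+1}}\le C\e^{-1/2},\qquad X_t\{|f|\ge\vartheta/4\}\le m .
\end{equation}
On any ball of radius $O(r)$, this $f$ is within $C\e^{1/2}$ of its Taylor polynomial of degree $k$.

\emph{Step 1: a supermartingale.} For a Borel set $G$ and a constant $\bar\gamma>0$, let
\begin{equation}\label{sub}
v_\tau=\frac{P_\tau1_G}{m+\bar\gamma\tau/2}.
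\end{equation}
If $\gamma P_\tau1_G\le\bar\gamma$, then $\partial_\tau v-\frac12\Delta v+\frac12\gamma v^2\le0$. By It\^o's formula, $\exp(-X_{t'}(v_{t-t'}))$ is then a supermartingale in $t'<t$. We may pass to $t'=t$, since $X_{t'}(P_{t-t'}1_G)\to X_t(G)$ by martingale convergence. Taking $\bar\gamma=\gamma_1$ gives
\begin{equation}\label{heavy}
\PP(X_t(G)\le m)\le e\cdot\exp(-c\nu(G)/h).
\end{equation}

\emph{Step 2: points of high leverage lie in a set of small $\nu$-measure.} Partition $\T$ into cubes $Q$ of side comparable to $r$. On each cube consider the polynomials $p$ of degree at most $k$ whose coefficients at the centre lie in $\e\mathbb Z\cap[-1/\e,1/\e]$. There are at most $\e^{-C}$ pairs $(Q,p)$. Call a pair \emph{light} if $\nu(Q\cap\{|p|\ge\vartheta\})\le h\ell^2$, and define
\[
\mathcal B=\bigcup_{(Q,p)\text{ light}}Q\cap\{|p|\ge\tfrac12\}.
\]
By \eqref{heavy}, outside an event of negligible probability, every other pair satisfies $X_t(Q\cap\{|p|\ge\vartheta\})>m$. On the cube containing $x$, the function in \eqref{witness} is within $\vartheta/2$ of one of our polynomials. So outside this event, $\{K_\e>\omega\}\subset\mathcal B$.

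Let $n$ be the dimension of the space of polynomials of degree at most $k$. Take a Poisson process on $Q$ with intensity $\nu/(h\ell^2)$. Call one of its points exposed if some light $p$ has $|p|\ge\frac12$ there and $|p|<\vartheta$ at all the other points. There are at most $n$ exposed points. Indeed, $n+1$ of them would give a strictly diagonally dominant matrix $(p_i(x_j))$ of size $n+1$ and rank at most $n$. By Mecke's formula, the expected number of exposed points is at least $e^{-1}\nu(\mathcal B\cap Q)/(h\ell^2)$. Therefore
\begin{equation}\label{light}
\nu(\mathcal B)\le Cr^{-d}h\ell^2 .
\end{equation}

\emph{Step 3: a small family of test sets.} Now partition $\T$ into cubes $q$ of diameter at most $\sqrt m$. Let $z$ be the centre of $q$. For $p=\sum_{|\alpha|\le k}c_\alpha(y-z)^\alpha$, write $[p]_\rho=\sum|c_\alpha|\rho^{|\alpha|}$. Let $\mathcal N_q$ consist of those $p$ with $[p]_{\sqrt m}\ge\frac12$ for which each nonzero $|c_\alpha|$ is an integer power of $1+\vartheta$ in $[\e,1/\e]$. Then $\#\mathcal N_q\le\ell^C$. Put
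\[
G(q,p)=\big\{y\in B(z,r):|p(y)|\ge2\vartheta[p]_{|y-z|\vee\sqrt m}\big\}.
\]

Suppose that \eqref{witness} holds for some $x\in q$. Rounding the Taylor coefficients of $f$ at $z$ towards zero gives $p$ with $|f(y)-p(y)|\le\vartheta[p]_{|y-z|}+C\e^{1/2}$ on $B(z,r)$. Evaluating at $x$ shows that $p\in\mathcal N_q$. Also $|f|\ge\vartheta/4$ on $G(q,p)$. Thus
\begin{equation}\label{cover}
q\cap\{K_\e>\omega\}\neq\emptyset\quad\Longrightarrow\quad X_t(G(q,p))\le m\ \text{ for some }p\in\mathcal N_q .
\end{equation}

We claim that, for small $\e$, each $G=G(q,p)$ satisfies
\begin{equation}\label{dense}
P_\tau1_G(y)\ge1-\zeta\qquad\text{if }m\le\tau\le h\text{ and }|y-z|\le\ell\sqrt\tau .
\end{equation}
Let $\xi$ be a standard Gaussian vector, let $\tilde p(\xi)=p(y+\sqrt\tau\xi)$, and let $N$ be the sum of the absolute values of the coefficients of $\tilde p$. Since $[\cdot]_\rho$ is submultiplicative, $[p]_{2\ell\sqrt\tau}\le(3\ell)^kN$. Also $2\ell\sqrt\tau<r$. Hence $y+\sqrt\tau\xi\notin G$ implies that $|\xi|>\ell$ or $|\tilde p(\xi)|\le2\cdot3^kN/\ell$. Both probabilities tend to zero uniformly. For the second, use that the normalized polynomials form a compact set and that each has a null zero set. This proves \eqref{dense}.

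\emph{Step 4: the size-biased estimate.} Let $\sigma'$ be the first time $t'\ge t-h$ at which $\|\gamma(t',X_{t'},\cdot)-\gamma(t-h,\mu,\cdot)\|_\infty\ge\zeta\gamma_0/2$. The Burkholder--Davis--Gundy inequality bounds every $L^j$ norm of $\sup_{t-h\le t'\le t}\|X_{t'}-\mu\|$ by $C_jh^{1/2}$. Since $\gamma$ is uniformly continuous on compact sets, $\PP(\sigma'\le t)$ is negligible.

Fix $G=G(q,p)$ and put $\gamma_*=\gamma(t-h,\mu,z)$. Use \eqref{sub} with $\bar\gamma=(1+\zeta)\gamma_*$. Before $\sigma'$ we have $|\gamma-\gamma_*|\le\zeta\gamma_*$ on $B(z,2r)$. Outside this ball, $P_\tau1_G$ is negligible for $\tau\le h$. So before $\sigma'$, on all of $\T$,
\[
\gamma P_\tau1_G\le\bar\gamma,\qquad \gamma v_\tau\ge(1-\zeta)\gamma_*v_\tau-1 .
\]
For a Brownian motion $B$, define
\[
\phi_\tau(y)=\E_y\Big[1_{q\cap\mathcal B}(B_\tau)\exp\Big(\tau-(1-\zeta)\gamma_*\int_0^\tau v_\rho(B_{\tau-\rho})\,d\rho\Big)\Big].
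\]
Then $-\partial_\tau\phi+\frac12\Delta\phi-\gamma v\phi\le0$ before $\sigma'$. By It\^o's formula and Step 1, the process $X_{t'}(\phi_{t-t'})\exp(-X_{t'}(v_{t-t'}))$ stopped at $\sigma'$ is a nonnegative supermartingale. It follows that
\[
\E\big[X_t(q\cap\mathcal B);\ \sigma'>t,\ X_t(G)\le m\big]\le e\,\mu(\phi_h).
\]
Except with negligible probability, $|B_{h-\rho}-B_h|\le(\ell-1)\sqrt\rho$ for all $\rho\in[m,h]$. If also $B_h\in q$, then \eqref{dense} gives
\[
(1-\zeta)\gamma_*\int_0^hv_\rho(B_{h-\rho})\,d\rho
\ge\int_m^h\frac{(1-\zeta)^2\gamma_*\,d\rho}{m+(1+\zeta)\gamma_*\rho/2}
\ge(2-6\zeta)\log\frac hm-C .
\]
Sum over $q$ and $p$, using Step 2 and \eqref{cover}. The conditional version of the left side of \eqref{tail} is at most $C\ell^C(m/h)^{2-6\zeta}\nu(\mathcal B)$ plus a negligible term. Together with \eqref{light} and $h/m\le1/\e$, this proves \eqref{tail}.
\end{proof}

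\section{Existence and uniqueness of solutions}\label{sec3}

\subsection{Weak existence and reductions}\label{reductions}
For $b=0$, existence under $\mathbf{H1}$ is classical \cite{MR,Per02}. One freezes the measure argument of $\gamma$ on short time intervals, obtains tightness from the boundedness of $\gamma$, and passes to the limit by continuity.

Dawson's Girsanov transformation \cite{Daw} gives a bijection between the laws of solutions with growth rate $b$ and those with growth rate $0$. Its densities are the stochastic exponentials of $\pm\iint(b/\gamma)\,dM$, where $M$ is the martingale measure of $X$. They are martingales when stopped at $\sigma_R$. Under the stopped measures, $\sigma_R\le T$ has probability $O(1/R)$, so they are true martingales. We may therefore assume $b=0$.

Next we reduce $\R^d$ to the torus by Iscoe's barrier argument \cite{Isc}. Let $\phi$ be smooth with values in $[0,1]$, equal to $1$ on $B_{1/2}$ and to $0$ outside $B_1$. For $C_0$ large and all $\epsilon\in(0,1)$, the function $v=C_0N^{-2}(\epsilon+\phi(x/N))^{-2}$ satisfies $\Delta v\le\gamma_0v^2$. Thus $1-e^{-X_t(v)}$ is a supermartingale. Suppose $\mu_0$ is supported in $B_{N/2}$. Letting $\epsilon\to0$ shows that $X$ ever charges the complement of $B_N$ with probability at most $CN^{-2}$.

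On the torus of side $8N$, put $\chi=\phi(\cdot/2N)$ and
\[
\gamma^N(t,\mu,x)=\chi(x)\gamma(t,\chi\mu,x)+(1-\chi(x))\gamma_0 .
\]
This rate satisfies $\mathbf{H1}$--$\mathbf{H3}$, and $X$ solves the corresponding problem until it charges the complement of $B_N$. If the torus problem is well posed, the stopped process can be continued as its solution. The law of $X$ is then within $CN^{-2}$, in total variation, of a law that does not depend on the choice of $X$. It therefore suffices to take $E=\T$.

Finally, interpolation between $\mathbf{H2}$ and $\mathbf{H3}$ shows that, for $s'<s$, the map $\mu\mapsto\gamma(t,\mu,\cdot)$ is H\"older from $H^{-s'}$ to $C^{s'}$ with exponent $\beta(1-s'/s)$. Given $\beta'\in(\frac12,\beta)$ and $s'$, this exponent exceeds $\beta'$ for large $s$. After renaming $\beta'$ and $s'$, it suffices to prove uniqueness under
\begin{equation}\label{holder}
\|\gamma(t,\mu,\cdot)-\gamma(t,\nu,\cdot)\|_{C^s}\le C\|\mu-\nu\|^\beta,\qquad t\le T,\quad\mu,\nu\in\M_R,
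\end{equation}
where
\[
\kappa=\frac{2\beta-1}{20},\qquad s\ge\max\big(d+3,\ 7d/\kappa,\ s_1(\kappa/7,d)\big).
\]

\subsection{The Poisson skeleton}\label{skel}
We use the following case of the Markov mapping theorem \cite{Ku}, \cite[Theorem A.15]{KR}, \cite[Theorem A.2]{EK19}.

\begin{theorem}[Kurtz]\label{mmt}
Let $S,S_0$ be Polish spaces and $\pi:S\to S_0$ a Borel map. Let $\alpha$ be a probability kernel from $S_0$ to $S$ with $\alpha(y,\pi^{-1}y)=1$. Let $\mathcal G\subset C_b(S)\times C_b(S)$ be a linear operator with separable graph and $\mathcal G1=0$, whose domain is a separating algebra. Assume that its martingale problem has a c\`adl\`ag solution from each point.

Let $\tilde Y$ be a continuous solution, started from $y$, of the martingale problem for $\{(\alpha\Psi,\alpha\mathcal G\Psi)\}$. Then there is a solution $\Xi$ for $\mathcal G$, with initial law $\alpha(y,\cdot)$, such that $\pi(\Xi)$ and $\tilde Y$ have the same law as functions defined for almost every time. For almost every $t$, the conditional law of $\Xi_t$ given the past of $\pi(\Xi)$ is $\alpha(\pi(\Xi_t),\cdot)$.
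\end{theorem}

Write $\gamma_t=\gamma(t,X_t,\cdot)$, $g_t=\sqrt{\gamma_t}$ and $a_t=a(X_t)$. The symbols $\gamma_0,\gamma_1$ still denote the bounds in $\mathbf{H1}$, and time indices will often be omitted.

\begin{lemma}\label{lift}
Let $X$ be a solution and let $\lambda\ge1$. There is a filtered probability space carrying a copy of $X$, a c\`adl\`ag process $\eta$ of finite point measures, and a cylindrical Wiener process $W$ on $H$, with the following properties.
\begin{enumerate}
\item[(i)] $\eta_0$ is Poisson with intensity $\lambda\mu_0$. For almost every $t$, given $(X_r)_{r\le t}$, the measure $\eta_t$ is Poisson with intensity $\lambda X_t$.
\item[(ii)] $\eta$ solves the martingale problem for Brownian particles that split in two, and die, each at rate $\lambda\gamma_t(x)/2$. Its covariation with $W$ is zero.
\item[(iii)] In $H$,
\begin{equation}\label{Xeq}
dX=\big[\tfrac12\Delta X+\gamma^*(\eta-\lambda X)\big]dt+g^*a^{1/2}dW .
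\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
Let $S$ be the locally compact space of triples $(t,\mu,\eta)$, and let $\pi$ forget $\eta$. Let $\alpha$ sample $\eta$ as a Poisson process of intensity $\lambda\mu$. The domain of $\mathcal G$ is spanned by $1$ and the functions
\[
\Psi=e^{-ct-\mu(f)}\prod_{x\in\eta}h(x),
\]
where $c>0$ and $f,h$ are smooth with $f>0$ and $0<h<1$. Define
\[
\frac{\mathcal G\Psi}{\Psi}=-c+\tfrac12\mu(\gamma f^2-\Delta f)-(\eta-\lambda\mu)(\gamma f)
+\eta\Big(\frac{\Delta h+\lambda\gamma(1-h)^2}{2h}\Big).
\]
This is the generator described by (ii) and (iii).

It satisfies the positive maximum principle. Indeed, at a maximum the derivative in the direction $\delta_x$ of the variable $\mu$ is nonpositive everywhere and vanishes on the support of $\mu$. On that support, its Laplacian in $x$ and the second derivative in the direction $\delta_x$ are therefore nonpositive. The time and particle terms are also nonpositive.

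By \cite[Theorem 4.5.4 and Corollary 4.3.7]{EK}, solutions exist in the one-point compactification of $S$, and every solution has a c\`adl\`ag version there. The functions $\Psi_\epsilon=1-e^{-\epsilon(t+\mu(1)+\eta(1))}$ satisfy $\mathcal G\Psi_\epsilon\le\epsilon+\gamma_1\Psi_\epsilon$. Letting $\epsilon\to0$ shows that solutions do not explode.

Put $v=f+\lambda(1-h)$. The exponential formula and Mecke's formula give
\[
\alpha\Psi=e^{-ct-\mu(v)},\qquad
\alpha\mathcal G\Psi=\big[-c+\tfrac12\mu(\gamma v^2-\Delta v)\big]e^{-ct-\mu(v)} .
\]
So $(t,X_t)$ solves the averaged martingale problem, and Theorem \ref{mmt} gives the copy of $X$ and (i).

The exponential martingales identify the joint semimartingale characteristics of the processes $X(f)$ and $\eta(f')$ \cite[Section II.2]{JS}. These are the characteristics in (ii) for $\eta$. The process $X$ has the drift in \eqref{Xeq}, and a continuous martingale part that has covariance $g^*ag$ and is orthogonal to $\eta$. The representation theorem \cite[Theorem 8.2]{DZ}, applied after adjoining an independent Wiener process, supplies $W$.
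\end{proof}

\subsection{Lipschitz approximation and the controlled process}
Let $\lambda$ be large, and set
\[
L=\lambda^\kappa,\quad\Lambda=\frac{\lambda^2}{L^6},\quad
\e_0=\frac\lambda\Lambda=\frac{L^6}\lambda,\quad\e_1=\lambda^{-3},\quad\e_2=\lambda^{-6},\quad\e_3=\lambda^{-7}.
\]
In the symbols $|\cdot|$, $\|\cdot\|$, $J$, $K$ and $\mathsf r$, a subscript $i$ now stands for $\e_i$. Put $\Theta_t=1+X_t(K_3^2)$. Before $\sigma_R$, estimate \eqref{dim} and Proposition \ref{leverage} give
\begin{equation}\label{basic}
X(K_i)\le CL,\qquad X(K_0^2)\le C\lambda L^{-5},\qquad\E\int_0^{T\wedge\sigma_R}\Theta\,dt\le CL .
\end{equation}

Let $\Pi$ be the nearest-point projection of $H$ onto $\M_R$. Choose a finite Lipschitz partition of unity $(\chi_j)$ on $\M_R$, with $\chi_j$ supported within distance $\lambda^{-4}$ of a point $\nu_j\in\M_R$. The map $\hat\gamma(t,z)=\sum_j\chi_j(\Pi z)\gamma(t,\nu_j,\cdot)$ takes values in $\mathcal C$ and is Lipschitz from $H$ to $C^s$.

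Let $\Delta_\lambda$ be the Laplacian composed with the projection onto frequencies at most $\lambda^{10}$. It is bounded and nonpositive on $H$, and
\begin{equation}\label{cutoff}
\|(\Delta-\Delta_\lambda)f\|_\infty\le C\lambda^{-10}\|f\| .
\end{equation}

We use two approximations of $X$, both started from $\mu_0$:
\begin{equation}\label{system}
\begin{aligned}
dY&=\big[\tfrac12\Delta_\lambda Y+\hat\gamma^*(\eta-\lambda Y)\big]dt+\hat g^*B^Yd\widetilde W,&\qquad B^Y&=a(\eta/\lambda)^{1/2},\\
dZ&=\big[\tfrac12\Delta_\lambda Z+\hat\gamma^*(\eta-\lambda Z)\big]dt+\hat g^*B^Zd\widetilde W,& B^Z&=\psi_{\e_1}(a(Y)).
\end{aligned}
\end{equation}
Here $\hat\gamma=\hat\gamma(t,Z_t)$, $\hat g=\sqrt{\hat\gamma}$ and $d\widetilde W=dW+u\,dt$. Thus $Y$ estimates the covariance of the noise from the particles, and $Z$ estimates it from $Y$. Write
\[
D=X-Y,\quad F=X-Z,\quad U=\frac\eta\lambda-X,\quad S^Y=a^{1/2}-B^Y,\quad S^Z=a^{1/2}-B^Z,
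\]
and $\delta=\|\gamma-\hat\gamma\|_{C^s}$. Define
\[
\tau=T\wedge\sigma_R\wedge\inf\big\{t:|D_t|_0^2+\e_0^{-1}\|F_t\|^2\ge L^2/\lambda\big\}.
\]

The control $u$ is switched off after periods of high leverage. These are recorded by the solution of
\begin{equation}\label{theta}
\dot\theta=C_*\Theta(1+\theta)-c_*\lambda\theta,\qquad\theta_0=1/\lambda,
\end{equation}
where $C_*\ge1\ge c_*>0$ will be chosen later. Regarding $F\in H$ as a function, set
\begin{equation}\label{control}
u=\Lambda B^Z(\hat g^{-1}F)\,1_{\{t<\tau,\ \theta\le1\}} .
\end{equation}
The process $\theta$ depends only on $X$, and the coefficients are locally Lipschitz in $(Y,Z)$. The controlled system can therefore be solved up to $\tau$. After $\tau$ we have $u=0$, and the coefficients have linear growth, so the solution exists on $[0,T]$.

On $[0,\tau)$, the process $u$ is bounded and $\|Y\|\le C$. By the definition of $\tau$, \eqref{holder} and $\lambda^{2\beta-1}=L^{20}$,
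\begin{equation}\label{crude}
|D|_0^2\le\frac{L^2}\lambda,\qquad\|F\|\le\frac{L^4}\lambda,\qquad
\delta^2\le C\|F\|^{2\beta}+C\lambda^{-4}\le\frac1\lambda .
\end{equation}

\begin{lemma}\label{noiseZ}
On $[0,\tau)$,
\begin{gather}
\|S^Z\|_{\HS}^2\le CL\min\big(\e_0,\ |D|_2^2+\lambda^{-3}\big),\label{Z1}\\
|S^Z|_0^2\le CL\Theta|D|_2^2+C\lambda^{-2},\label{Z2}\\
\|J_0^{1/2}((B^Z)^2-a)\|_{\rm op}\le CL^{-1}\e_0^{1/2}.\label{Z3}
\end{gather}
\end{lemma}

\begin{proof}
Lemma \ref{roots}(a),(b) and Lemma \ref{relative} give $\|S^Z\|_{\HS}^2\le CL(|D|_i^2+\e_i)$ for $i=0,1$. This implies \eqref{Z1}.

If $\mathsf r_1(D)\le\frac12$, Lemma \ref{roots}(a),(c) gives $|S^Z|_0^2\le C\mathsf r_1(D)^2+CL\e_1/\e_0$. Otherwise \eqref{Z1} gives $|S^Z|_0^2\le CL\le4CL\,\mathsf r_1(D)^2$. Since $\mathsf r_1(D)^2\le C\Theta|D|_2^2$ by Lemma \ref{relative}, we obtain \eqref{Z2}.

By Lemma \ref{roots}(d), the left side of \eqref{Z3} is at most $CL^{1/2}|D|_0+2\e_1^{1/2}$. Now use \eqref{crude}.
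\end{proof}

\begin{lemma}\label{noiseY}
Let $G=L+\lambda|U|_0^2+\eta(K_0)/\lambda$. Then $|S^Y|_0^2\le CG$ on $[0,\tau)$. For every $p\ge1$,
\[
\E\int_0^\tau G^p\,dt\le C_pL^p,\qquad
\E\int_0^\tau\big(|S^Y|_2^2+|U|_2^2\big)dt\le\frac{CL^2}\lambda .
\]
\end{lemma}

\begin{proof}
We always have $|S^Y|_i^2\le2X(K_i)+2\eta(K_i)/\lambda$, which gives the first claim.

For the others, replace $\tau$ by $T\wedge\sigma_R$ and use Lemma \ref{lift}(i). Write $\E_X$ for expectation given the past of $X$. Since $K_0/\lambda\le C$ and $X(K_0)\le CL$, Rosenthal's inequality for Hilbert-valued Poisson integrals gives $\E_XG^p\le C_pL^p$. The Poisson isometry gives
\[
\E_X|U|_2^2\le CL/\lambda,\qquad \E_X\mathsf r_3(U)^2\le\Theta/\lambda,\qquad\E_XU(K_2)^2\le\Theta/\lambda .
\]
If $\mathsf r_3(U)\le\frac12$, then Lemma \ref{roots}(a),(c) with $\e=\e_3$ gives
\[
|S^Y|_2^2\le C\mathsf r_3(U)^2+CL(1+\eta(1)/\lambda)\,\e_3/\e_2 .
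\]
Otherwise,
\[
|S^Y|_2^2\le4X(K_2)+2U(K_2)\le CL\,\mathsf r_3(U)^2+4\mathsf r_3(U)|U(K_2)| .
\]
Hence $\E_X|S^Y|_2^2\le CL\Theta/\lambda$, and \eqref{basic} completes the proof.
\end{proof}

\subsection{Energy estimates}
Put $\Gamma=\delta^2G+\lambda^{-3}$. The letter $N$ denotes a continuous local martingale, which may change from line to line.

\begin{proposition}\label{energy}
On $[0,\tau)$, for $i\in\{0,2\}$,
\begin{align}
d|D|_i^2&\le\Big[\big(CX(K_i^2)-c\lambda\big)|D|_i^2+C\Big(\frac{\|u\|^2+L}\lambda+|S^Y|_i^2+|U|_i^2\Big)\Big]dt+dN,\label{E1}\\
d\|F\|^2&\le\Big[-c\lambda\|F\|^2-c\frac{\|u\|^2}\Lambda+C\big(\|S^Z\|_{\HS}^2+\Gamma\big)\Big]dt+dN,\label{E2}\\
d|F|_0^2&\le\Big[-c\lambda|F|_0^2-c\Lambda\|F\|^21_{\{\theta\le1\}}+C\big(|S^Z|_0^2+\Gamma\big)\Big]dt+dN.\label{E3}
\end{align}
In \eqref{E1} with $i=0$, we have $d\langle N\rangle\le C|D|_0^2G\,dt$. In \eqref{E2}, we have $d\langle N\rangle\le C\e_0\|F\|^2G\,dt$. The constants do not depend on $c_*$ or $C_*$.
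\end{proposition}

\begin{proof}
Subtracting \eqref{system} from \eqref{Xeq} gives
\begin{equation}\label{Deq}
dD=\big[\tfrac12\Delta_\lambda D-\lambda\hat\gamma^*D+\rho-\hat g^*B^Yu\big]dt+\Sigma\,dW,
\end{equation}
where
\[
\rho=\lambda(\gamma-\hat\gamma)^*U+\tfrac12(\Delta-\Delta_\lambda)X,\qquad
\Sigma=(g-\hat g)^*a^{1/2}+\hat g^*S^Y .
\]
The equation for $F$ is the same, with $B^Z,S^Z$ in place of $B^Y,S^Y$. By \eqref{mult} and \eqref{cutoff},
\begin{equation}\label{sources}
|\rho|_i^2/\lambda\le C\lambda\delta^2|U|_i^2+C\lambda^{-3},\qquad|\Sigma|_i^2\le CL\delta^2+C|S^Y|_i^2 .
\end{equation}

The function $(X,D)\mapsto V=\langle(a(X)+\e_i)^{-1}D,D\rangle$ is smooth near $\M_R\times H$. Put $f=J_iD$, so that $V=\|f\|_i^2$ and $f^2\le VK_i$ pointwise. For an orthonormal basis $(e_k)$ of $H$, It\^o's formula reads
\[
dV=2\langle f,dD\rangle-\langle f^2,dX\rangle+\sum_k\big|\Sigma e_k-a(g^*a^{1/2}e_k)f\big|_i^2\,dt .
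\]
Let $(h_j)$ be an orthonormal basis for $\|\cdot\|_i$. Then $\sum_jh_j^2=K_i$, and
\[
\sum_k\big|a(g^*a^{1/2}e_k)f\big|_i^2=\sum_jX(\gamma f^2h_j^2)=X(\gamma f^2K_i)\le CVX(K_i^2).
\]
By \eqref{cutoff}, the Laplacian terms contribute
\[
X(f\Delta_\lambda f)+\e_i\langle f,\Delta_\lambda f\rangle-\tfrac12X(\Delta f^2)
\le-X(|\nabla f|^2)+C\lambda^{-10}\|f\|^2\le V .
\]
By \eqref{accretive} and $\delta^2\le1/\lambda$, the damping terms contribute
\[
-2\lambda\big[X(\hat\gamma f^2)+\e_i\langle f,\hat\gamma f\rangle\big]+\lambda X(\gamma f^2)-\eta(\gamma f^2)
\le-c\lambda V-\eta(\gamma f^2).
\]
Applying Young's inequality to $2\langle f,\rho\rangle$, we find that the drift of $V$ is at most
\begin{equation}\label{drift}
\big(CX(K_i^2)-c\lambda\big)V-\eta(\gamma f^2)-2\langle f,\hat g^*B^Yu\rangle+C|\rho|_i^2/\lambda+2|\Sigma|_i^2 .
\end{equation}
The control term satisfies
\[
2|\langle f,\hat g^*B^Yu\rangle|\le2\big(\eta(\hat\gamma f^2)/\lambda\big)^{1/2}\|u\|\le\eta(\gamma f^2)+C\|u\|^2/\lambda .
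\]
Together with \eqref{sources} and \eqref{crude}, this proves \eqref{E1}. The bracket of the martingale part grows at rate at most $CV|\Sigma|_i^2+CV^2X(K_i^2)$. For $i=0$ this is at most $CVG$, by \eqref{basic} and \eqref{crude}.

We turn to $F$. Suppose first that $\theta\le1$. Since $\hat g^*a\hat g^{-1}=a$, the choice \eqref{control} and estimate \eqref{Z3} give
\begin{equation}\label{push}
\hat g^*B^Zu=\Lambda aF+v,\qquad|v|_0\le CL^{-1}\Lambda\e_0^{1/2}\|F\|,\qquad\|u\|^2\le C\Lambda^2\|F\|_0^2 .
\end{equation}
In the drift of $\|F\|^2$, the damping and the control therefore contribute at most
\[
-\gamma_0\lambda\|F\|^2-2\Lambda X(F^2)+CL^{-1}\Lambda\|F\|_0^2\le-c\Lambda\|F\|_0^2 .
\]
Here we used $\Lambda\|F\|_0^2=\Lambda X(F^2)+\lambda\|F\|^2$. The right side is at most $-c\lambda\|F\|^2-c\|u\|^2/\Lambda$, with a smaller $c$. Estimating $\rho$ and $\Sigma$ as before gives \eqref{E2}. The bound on its bracket follows from \eqref{Z1} and \eqref{crude}.

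For \eqref{E3}, use \eqref{drift} for $F$ with $i=0$, and note that $X(K_0^2)=o(\lambda)$. By \eqref{push},
\[
\langle J_0F,\Lambda aF\rangle=\Lambda\|F\|^2-\lambda|F|_0^2\ge0,\qquad|\langle J_0F,v\rangle|\le CL^{-1}\Lambda\|F\|^2 .
\]
Since the first quantity is nonnegative, we may keep only a small fixed multiple of it. Combined with the term $-c\lambda|F|_0^2$, this yields \eqref{E3}.

If $\theta>1$, then $u=0$, and both inequalities follow with the control terms omitted.
\end{proof}

\begin{proposition}\label{exit}
We have $\limsup_{\lambda\to\infty}\PP(\tau<T)\le\mu_0(1)/R$.
\end{proposition}

\begin{proof}
For $i\in\{0,2\}$, set $V_i=|D|_i^2+A\e_0^{-1}\|F\|^2$. Since $\e_0\Lambda=\lambda$, we can fix $A\ge1$ so large that the negative control term in \eqref{E2} absorbs the positive one in \eqref{E1}. By \eqref{basic}, \eqref{crude}, \eqref{Z1} and Lemma \ref{noiseY},
\[
dV_0\le(-c\lambda V_0+CG)\,dt+dN,\qquad d\langle N\rangle\le CV_0G\,dt .
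\]
For $p\ge2$, It\^o's formula and Young's inequality bound the drift of $V_0^p$ by $C_p\lambda^{1-p}G^p$. As $V_0$ starts from zero,
\[
\PP\big(V_0(\tau)\ge L^2/\lambda\big)\le C_p\lambda L^{-p}.
\]
This tends to zero if $p>1/\kappa$. Finally, $X(1)$ is a martingale in the filtration of $X$, so $\PP(\sigma_R<T)\le\mu_0(1)/R$.
\end{proof}

\begin{proposition}\label{cost}
The constants $c_*,C_*$ can be chosen so that, as $\lambda\to\infty$,
\[
y:=\lambda^2\,\E\int_0^\tau\delta^2\,dt\longrightarrow0,\qquad\E\int_0^\tau\|u\|^2\,dt\longrightarrow0 .
\]
\end{proposition}

\begin{proof}
All integrals in this proof are over $[0,\tau]$ with respect to $dt$. All energies are nonnegative and start from zero, so local martingales can be discarded by localization. By \eqref{crude}, $y<\infty$. Splitting according to whether $G\le L^2$, and using Lemma \ref{noiseY} with large $p$, we get
\begin{equation}\label{Gamma}
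\E\int\Gamma\le CL^2\lambda^{-2}(1+y).
\end{equation}

\emph{Step 1: weights.} Equation \eqref{theta} implies $\theta\ge1/\lambda$ and
\[
\frac d{dt}\log(1+\theta)=C_*\Theta-c_*\lambda\frac\theta{1+\theta}.
\]
Hence, by \eqref{basic},
\begin{equation}\label{rare}
\E\int(\theta\wedge1)\le CL/\lambda .
\end{equation}
Put $w=\log(1+1/\theta)$. Then $(1+\theta)^{-1}\le w\le\min(1/\theta,L)$, and
\begin{equation}\label{weights}
\dot w\le-C_*\frac\Theta\theta+c_*\lambda w,\qquad\frac d{dt}\frac1\theta\le\frac{c_*\lambda}\theta .
\end{equation}

\emph{Step 2: the error $D$.} Combine \eqref{E1} for $i=2$ with \eqref{E2} and the second bound in \eqref{Z1}. The resulting term $CL\e_0^{-1}|D|_2^2$ is $o(\lambda)V_2$. Thus
\[
dV_2\le\big[(C_1\Theta-c_1\lambda)V_2+CG'\big]dt+dN,\qquad
G'=|S^Y|_2^2+|U|_2^2+\frac L\lambda+\frac\Gamma{\e_0}.
\]
By Lemma \ref{noiseY} and \eqref{Gamma}, $\E\int G'\le CL^2\lambda^{-1}(1+y)$. Choose $C_*=C_1+1$ and $c_*=\frac12\min(1,c_1,c)$, with $c$ from Proposition \ref{energy}. The product rule for $wV_2$, together with \eqref{weights} and $w\le1/\theta$, gives
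\begin{equation}\label{fineD}
\E\int\Big(\lambda w+\frac\Theta\theta\Big)|D|_2^2\le CL^3\lambda^{-1}(1+y).
\end{equation}

\emph{Step 3: the control.} Apply the product rule to $w\|F\|^2$. By \eqref{E2}, \eqref{Z1}, \eqref{Gamma} and \eqref{fineD},
\[
\Lambda^{-1}\E\int w\|u\|^2\le C\,\E\int w\big(L|D|_2^2+L\lambda^{-3}+\Gamma\big)\le CL^4\lambda^{-2}(1+y).
\]
Since $w\ge\log2$ whenever $u\neq0$, we obtain
\begin{equation}\label{ucost}
\E\int\|u\|^2\le CL^{-2}(1+y).
\end{equation}

\emph{Step 4: the error $F$.} Apply the product rule to $|F|_0^2/\theta$. By \eqref{E3}, \eqref{Z2}, \eqref{Gamma}, \eqref{fineD} and $1/\theta\le\lambda$,
\[
\Lambda\,\E\int1_{\{\theta\le1\}}\frac{\|F\|^2}\theta
\le C\,\E\int\frac{L\Theta|D|_2^2+\lambda^{-2}+\Gamma}\theta\le CL^4\lambda^{-1}(1+y).
\]
On $\{\theta\le1\}$ we use the Cauchy--Schwarz inequality and \eqref{rare}. On $\{\theta>1\}$ we use \eqref{crude} and \eqref{rare}. Together they give
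\[
\E\int\|F\|\le CL^6\lambda^{-2}(1+y)^{1/2}.
\]
By \eqref{crude} once more,
\[
y\le C\lambda^2\Big(\frac{L^4}\lambda\Big)^{2\beta-1}\E\int\|F\|+C\lambda^{-2}\le CL^{-10}(1+y)^{1/2}.
\]
Therefore $y\to0$, and \eqref{ucost} gives the second claim.
\end{proof}

\subsection{Proof of weak uniqueness}
We now complete the proof of Theorem \ref{main}. The jumps of $\eta$ have the form $\pm\delta_x$, and each sign has compensator $\frac\lambda2\gamma_t(x)\eta_{t-}(dx)dt$. By Girsanov's theorem \cite[Section III.3]{JS}, there are measures $\Q$ and $\Q^0$ on $\mathcal F_T$, equivalent to $\PP$, such that:
\begin{itemize}
\item under both, $\widetilde W$ is a cylindrical Wiener process;
\item the rate $\gamma$ in the compensator becomes $\hat\gamma$ under $\Q$, and $1$ under $\Q^0$.
\end{itemize}
The law of $\eta_0$ and the motion of the particles are unchanged. The densities are true martingales, because $u$ is bounded, the rates are comparable, and a birth--death process with bounded rates per particle does not explode.

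Under $\Q^0$, the process $\eta$ is a critical branching Brownian motion independent of $\widetilde W$. To see this, let $h$, with values in $(0,1]$, solve $\partial_th+\frac12\Delta h+\frac\lambda2(1-h)^2=0$ backwards from smooth terminal data. Then $\prod_{x\in\eta_t}h(t,x)$ is a bounded martingale. The covariation of $\eta$ and $\widetilde W$ is zero. So the product of this martingale with $\exp(i\langle\varphi,\widetilde W_t\rangle+t\|\varphi\|^2/2)$ is a martingale for each $\varphi\in H$. This determines the joint transition law.

System \eqref{system}, driven by $(\eta,\widetilde W)$, has a unique strong solution. Its coefficients do not involve $X$. Hence the law of $(\eta,\widetilde W,Y,Z)$ under $\Q^0$ is the same for all solutions $X$. The density $d\Q/d\Q^0$ is a fixed functional of $(\eta,Z)$. Consequently the law $\pi_{\lambda,R}$ of $Z$ under $\Q$ does not depend on the choice of $X$.

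On $\mathcal F_\tau$, the relative entropy of $\PP$ with respect to $\Q$ equals
\[
\E\int_0^\tau\Big[\tfrac12\|u\|^2+\lambda\,\eta\Big(\gamma\log\frac\gamma{\hat\gamma}-\gamma+\hat\gamma\Big)\Big]dt
\le C\,\E\int_0^\tau\big[\|u\|^2+\lambda\eta(1)\delta^2\big]dt .
\]
By Lemma \ref{lift}(i), the times at which $\eta(1)>2R\lambda$ make an exponentially small contribution. Proposition \ref{cost} therefore shows that the entropy tends to zero. By Pinsker's inequality, so does the total variation distance between $\PP$ and $\Q$ on $\mathcal F_\tau$.

Let $\Phi:C([0,T];H^{-s})\to[0,1]$ be Lipschitz. The variable $\Phi(Z)1_{\{\tau=T\}}$ is $\mathcal F_\tau$-measurable. On $\{\tau=T\}$ we have $\sup_{t\le T}\|X_t-Z_t\|\le L^4/\lambda$. Proposition \ref{exit} now gives
\[
\limsup_{\lambda\to\infty}\big|\E\Phi(X)-\pi_{\lambda,R}(\Phi)\big|\le2\mu_0(1)/R .
\]
Any two solutions $X,X'$ thus satisfy $|\E\Phi(X)-\E\Phi(X')|\le4\mu_0(1)/R$. Letting $R\to\infty$ proves uniqueness on $[0,T]$, and $T$ was arbitrary. \qed

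\section{Non-uniqueness for small exponents}\label{sec4}

At a small time $t$, the fluctuations of the population on the scale $\sqrt t$ reveal the branching rate used so far. We build a coefficient that reads this information and reproduces the rate.

\begin{proof}[Proof of Theorem \ref{counter}]
For $i=0,1$, let $X^i$ be super-Brownian motion started from Lebesgue measure, with deterministic rate $c_i(t)=1+i(t\wedge1)^{1/8}$. Let $M^i$ be its martingale measure, and let $p_t$ be the heat kernel. For $0<t\le1$ put
\[
w_t(\mu)=\|P_t\mu-1\|_{L^2},\qquad m_i(t)=\int_0^tc_i(r)p_{4t-2r}(0)\,dr,\qquad v=t^{1-d/2}.
\]
Then $m_i(t)\asymp v$, and $\sqrt{m_1(t)/m_0(t)}\ge1+3c't^{1/8}$ for some $c'>0$. We claim that, almost surely,
\begin{equation}\label{lln}
w_t(X^i_t)^2/m_i(t)=1+O(t^{1/6})\qquad\text{as }t\downarrow0 .
\end{equation}

It\^o's formula for $r\mapsto\|P_{2t-r}X^i_r-1\|_{L^2}^2$ gives
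\[
w_t(X_t^i)^2=\int_0^tc_i(r)p_{4t-2r}(0)X_r^i(1)\,dr+2\int_0^t\!\!\int\big(P_{4t-2r}X^i_r-1\big)\,dM^i .
\]
The first term differs from $m_i(t)$ by at most $C_pvt^{1/2}$ in $L^p(\PP)$.

For the second term, fix $r\le t$ and $x$. The martingale $N_\rho=P_{t+r-\rho}X^i_\rho(x)$, $\rho\le r$, starts from $1$ and satisfies $d\langle N\rangle\le Ct^{-d/2}N\,d\rho$. By the Burkholder--Davis--Gundy inequality,
\[
\|P_tX^i_r(x)-1\|_{L^p(\PP)}\le C_p(v^{1/2}+v)\le C_pvt^{-1/4}.
\]
Also $\|P_{4t-2r}X^i_r-1\|_\infty\le Ct^{-d/(2p)}\|P_tX^i_r-1\|_{L^p(\T)}$. So the stochastic integral has $L^{p/2}(\PP)$ norm at most $C_pvt^{1/4-d/(2p)}$ for large $p$.

It follows that $\xi_t=w_t(X^i_t)^2/m_i(t)-1$ satisfies $\|\xi_t\|_{L^p(\PP)}\le C_pt^{1/5}$ for every $p$. We have $\|P_tD\|_{L^2}\le Ct^{-s/2}\|D\|_{H^{-s}}$, and the martingale problem controls the time increments of $X^i$. These give a constant $C'$, independent of $p$, such that
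\[
\|\xi_t-\xi_{t'}\|_{L^p(\PP)}\le C_p\rho^{-C'}|t-t'|^{1/2},\qquad t,t'\in[\rho,2\rho].
\]
Use the first bound on a grid of mesh $\rho^{4C'+4}$, and Kolmogorov's criterion between grid points. For large $p$, this yields $\PP(\sup_{[\rho,2\rho]}|\xi|>\rho^{1/6})\le C\rho$. The Borel--Cantelli lemma along dyadic $\rho$ proves \eqref{lln}.

Let $\chi:\R\to[0,1]$ be Lipschitz, equal to $0$ on $(-\infty,c']$ and to $1$ on $[2c',\infty)$. Define
\[
\gamma(t,\mu)=1+t^{1/8}\chi\Big(t^{-1/8}\Big(\frac{w_t(\mu)}{\sqrt{m_0(t)}}-1\Big)\Big),\qquad0<t\le1,
\]
with $\gamma(0,\mu)=1$ and $\gamma(t,\mu)=\gamma(1,\mu)$ for $t>1$. This rate is continuous and takes values in $[1,2]$. Since $m_0(t)\ge ct^{1/2}$, for $t\le1$ we have
\[
|\gamma(t,\mu)-\gamma(t,\nu)|\le\min\big(t^{1/8},\,Ct^{-(4s+2)/8}\|\mu-\nu\|_{H^{-s}}\big)
\le C\|\mu-\nu\|_{H^{-s}}^{1/(4s+3)} .
\]

By \eqref{lln}, the stopping time $\tau_i=1\wedge\inf\{t:\gamma(t,X^i_t)\neq c_i(t)\}$ is almost surely positive. Up to $\tau_i$, the process $X^i$ solves \eqref{spde}. The set of solution laws from each initial time and state is nonempty and compact, and it is upper semicontinuous in the initial data. We may therefore continue $X^i$ after $\tau_i$ by a measurable selection of solutions \cite[Section 12.1]{SV}. Both resulting solutions satisfy \eqref{lln}, one with $m_0$ and the other with $m_1$. These two events are disjoint, so the laws are mutually singular.
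\end{proof}

\end{document}
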